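\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\vdim}{\mathrm{vdim}}
\newcommand{\delbar}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A characterisation of GW invariants]{A characterisation of Gromov--Witten invariants defined via global Kuranishi charts}
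\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirschi proved that the Gromov--Witten classes obtained from global Kuranishi charts satisfy the Kontsevich--Manin axioms, and that they are the classes of Ruan and Tian if the target is semipositive. We show that they are the only classes which satisfy these axioms and the product formula and which count regular embedded curves correctly. We also remove the semipositivity hypothesis: once marked points are added, the invariants of any closed symplectic manifold $X$, in any genus, are computed by Ruan--Tian perturbations. They are computed by embedded pseudoholomorphic curves in $X\times\bP^N$ as well. Combined with work of Schmaltz, this identifies them with the polyfold invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Ruan and Tian \cite{RT95,RT97} defined Gromov--Witten invariants by counting solutions of a Cauchy--Riemann equation whose perturbation depends on the stabilised domain. Such a perturbation vanishes on unstable sphere components. Multiple covers of spheres of negative Chern number can then form strata of excess dimension, so the construction is limited to semipositive manifolds.

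Virtual techniques remove this limitation. The one used here is that of global Kuranishi charts, constructed in all genera in \cite{HS,AMS}. Hirschi showed that the classes of \cite{HS} satisfy the axioms of Kontsevich and Manin \cite{KM}, see \cite[Theorem~1.2]{Hir}. She also showed that they agree with those of Ruan and Tian in the semipositive case \cite[Theorem~1.7]{Hir}. These results leave open whether another construction with the same properties must give the same numbers on a general manifold.

\subsection{The axioms}
Let $(X,\omega)$ be a closed symplectic manifold and assume throughout that $2g-2+n>0$. Set $Y_n=X^n\times\Mbar_{g,n}$ and write $\Phi=\ev\times\st$ for the map from any space of stable maps to $Y_n$. All (co)homology is rational unless stated otherwise, and $\pi$ denotes any map that forgets the last marked points.

A \emph{system of classes} on $X$ is a collection $I_{g,n,A}\in H_{\vdim}(Y_n)$, where $A\in H_2(X;\bZ)$ and $\vdim$ is the real virtual dimension. By Poincar\'e duality, we also view $I_{g,n,A}$ as a map $H^*(X^n)\to H^*(\Mbar_{g,n})$. Given an open set $O\subset Y_n$ and a proper map $\Phi\colon M\to O$ from an oriented manifold of dimension $\vdim$, we say that $I$ \emph{counts} $M$ if
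\[
\langle a,I_{g,n,A}\rangle=\int_M\Phi^*a\qquad\text{for all }a\in H_c^{\vdim}(O).
\]
The integral is the intersection number of $M$ with a compact rational cycle in $O$ that is dual to $a$. We consider the following properties. The first two are among the Kontsevich--Manin axioms.

\medskip
\noindent\textit{(Fundamental class)} $I_{g,n+1,A}(\alpha,1)=\pi^*I_{g,n,A}(\alpha)$.

\medskip
\noindent\textit{(Divisor)} $\pi_!\,I_{g,n+1,A}(\alpha,\gamma)=\langle\gamma,A\rangle\,I_{g,n,A}(\alpha)$ for $\gamma\in H^2(X)$.

\medskip
\noindent\textit{(Product)} $I^{X\times\bP^N}_{g,n,(A,e)}(\alpha\times\beta)=I^X_{g,n,A}(\alpha)\cdot I^{\bP^N}_{g,n,e}(\beta)$.

\medskip
\noindent\textit{(Enumerativity)} Let $J$ be $\omega$-tame and let $O\subset Y_n$ be open. If all $J$-holomorphic stable maps in $\Phi^{-1}(O)$ are regular embeddings of smooth curves, then $I$ counts $\Phi^{-1}(O)$.

\medskip
\noindent\textit{(Ruan--Tian)} Let $J$ be $\omega$-tame, let $\nu$ be a perturbation as in \S\ref{subsec:maps} and let $O\subset Y_n$ be open. If all $(J,\nu)$-maps in $\Phi^{-1}(O)$ are regular and have a smooth automorphism-free domain, then $I$ counts $\Phi^{-1}(O)$.

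\medskip
Enumerativity prescribes no contribution for multiple covers, ghost components or obstructed curves.

\subsection{Main results}
Write $\GW$ for the classes of \cite{HS}. Our first result turns \cite[Theorem~1.2]{Hir} into a characterisation.

\begin{theorem}\label{thm:unique}
There is exactly one way to assign a system of classes to every closed symplectic manifold so that the Kontsevich--Manin axioms, the Product axiom and Enumerativity hold. It is given by $\GW$. Of the Kontsevich--Manin axioms, only the Fundamental class and Divisor axioms are needed for uniqueness.
\end{theorem}

The second result concerns one manifold at a time. It extends \cite[Theorem~1.7]{Hir} to all closed symplectic manifolds.

\begin{theorem}\label{thm:RT}
Let $(X,\omega)$ be a closed symplectic manifold. Then $\GW$ is the only system of classes on $X$ that satisfies the Fundamental class, Divisor and Ruan--Tian axioms.

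More precisely, given a tame $J$ and $(g,n,A)$, there are integers $k\ge0$, $c>0$ and a class $\theta\in H^{2k}(Y_{n+k})$ with the following property. For a generic small perturbation $\nu$ supported in a suitable compact set, there is an open set $O\subset Y_{n+k}$ over which all $(J,\nu)$-maps are regular and have a smooth automorphism-free domain. For each $a\in H^{\vdim}(Y_n)$, the class $\theta\cdot\pi^*a$ has a lift $\tilde a\in H^*_c(O)$, and
\begin{equation}\label{eq:main}
\langle a,\GW_{g,n,A}\rangle=\frac1c\int_{\Phi^{-1}(O)}\Phi^*\tilde a .
\end{equation}
\end{theorem}

Some modification of the Ruan--Tian count is unavoidable. Without semipositivity, $\GW_{0,3,A}$ need not be integral, and then no pseudocycle represents it; see Example~\ref{ex:blowup}. The perturbation, on the other hand, can be dispensed with if the target is enlarged.

\begin{theorem}\label{thm:embedded}
Given $X$, $J$ and $(g,n,A)$, there are integers $N$, $e$ and $k$, a class $\theta$ on $(X\times\bP^N)^{n+k}\times\Mbar_{g,n+k}$ and a constant $c>0$ with the following property. For a generic almost complex structure $J'$ on $X\times\bP^N$ near the product structure, \eqref{eq:main} holds with $\Phi^{-1}(O)$ a manifold of regular embedded $J'$-holomorphic curves of genus $g$ and class $(A,e)$.
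\end{theorem}

The numbers $k$ and $N$ come from a compactness argument, and we obtain no effective bound for them.

\begin{corollary}\label{cor:polyfold}
For every closed symplectic manifold and in every genus, the polyfold Gromov--Witten invariants of \cite{HWZ17} agree with $\GW$.
\end{corollary}

The corollary uses Schmaltz's treatment of the forgetful map in polyfold theory \cite{Sch19}. Nothing else in this paper depends on polyfolds. The closest earlier comparison we know of is \cite{Sch23}, which treats semipositive manifolds in genus $0$. Ionel and Parker \cite{IP19} compare virtual and geometric fundamental classes when the moduli space has a thin compactification.

The idea of stabilising the domain by additional marked points, and dividing by a factorial afterwards, is due to Cieliebak and Mohnke \cite{CM}. They work in genus $0$ and place the points on a Donaldson hypersurface. Gerstenberger \cite{Ger} pursues this in higher genus. Ionel and Parker \cite{IP13} describe a programme, also based on such hypersurfaces, for characterising the virtual class through Ruan--Tian perturbations.

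We use no hypersurface, so $J$ and $\nu$ do not have to be adapted to one. The class $\theta$ is a product of divisor classes on $Y_{n+k}$. It vanishes near the image of all stable maps whose domain has automorphisms, while the axioms show that integrating it over the added points multiplies the invariants by $c$. This is proved in \S\ref{sec:theta}. The three theorems are deduced in \S\S\ref{sec:RT}--\ref{sec:embedded}, and the corollary in \S\ref{sec:polyfold}.

\section{Review of moduli spaces and virtual classes}\label{sec:review}

\subsection{Stable maps and perturbations}\label{subsec:maps}
Let $\Mbar^*_{g,n}\subset\Mbar_{g,n}$ be the smooth variety of curves without nontrivial automorphisms. Let $\cU$ be the complement of the nodes and marked points in its universal curve. A \emph{perturbation} $\nu$ is a smooth, compactly supported section over $\cU\times X$ of the bundle of antilinear maps from the vertical tangent bundle of $\cU$ to $TX$. For compact $T\subset\cU$, let $\cP(T)$ be the Fr\'echet space of perturbations supported in $T\times X$.

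A \emph{$(J,\nu)$-map} is a stable map $u\colon C\to X$ with $\delbar_Ju=\nu(\kappa,u)\circ d\kappa$, where $\kappa$ contracts the marked curve $C$ onto its stabilisation. The right-hand side is zero wherever $\kappa$ does not take values in $\cU$. These maps satisfy Gromov compactness \cite[Proposition~3.1]{RT95}. Having an automorphism-free domain is an open condition in the Gromov topology. Note that such a domain is stable.

An \emph{injective point} of a stable map is a smooth point $z$ of its domain with $du(z)\ne0$ and $u^{-1}(u(z))=\{z\}$. We call a $J$-holomorphic stable map \emph{simple} if every nonconstant component has an injective point and every connected union of constant components has arithmetic genus $0$. This is an open condition too, even when $J$ varies. Indeed, the limit of a nonconstant component contains a nonconstant component, and injective points persist under Gromov convergence. The limit of a constant subcurve is a constant subcurve of the same arithmetic genus.

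\begin{lemma}\label{lem:transversality}
\begin{enumerate}[\normalfont(i)]
\item Let $V\subset\Mbar_{g,n}^*$ be open, and suppose that the interior of $T$ meets every component of every curve in $V$. For any tame $J$ and generic $\nu\in\cP(T)$, the $(J,\nu)$-maps whose domain belongs to $V$ and has $j$ nodes are regular and form a manifold of dimension $\vdim-2j$.
\item For generic tame $J$, the same holds for the simple $J$-holomorphic stable maps with $j$ nodes. If $\dim X\ge6$, those with smooth domain which are not embeddings lie in the images of countably many manifolds of dimension at most $\vdim-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual Sard--Smale argument; see \cite{RT97} and \cite[Chapters~3, 6]{MS}. An element of the cokernel of the universal linearised operator solves the adjoint equation on each component. It has at most simple poles at the nodes, with opposite residues on the two branches.

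In (i), varying $\nu$ shows that it vanishes on an open subset of each component, hence everywhere by unique continuation. In (ii), varying $J$ near the images of injective points shows that it vanishes on the nonconstant components. On a maximal constant subcurve, it is then a vector-valued section of the dualising sheaf of a curve of arithmetic genus $0$, so it vanishes there too.

The last assertion follows from the transversality of two-point and $1$-jet evaluations on simple curves \cite{OZ}. Double points occur in codimension $\dim X-4$ and critical points in codimension $\dim X-2$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $W\subset\Omega\subset Y_n$ be compact sets. Suppose that $\Omega\setminus W$ is covered by the images of countably many smooth maps from manifolds of dimension at most $D-2$. If $b\in H^D(Y_n)$ vanishes on a neighbourhood of $W$, then $b$ lifts to $H^D_c(Y_n\setminus\Omega)$.
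\end{lemma}

\begin{proof}
The covering dimension of $\Omega\setminus W$ is at most its Hausdorff dimension, hence at most $D-2$. Thus $\check H^D_c(\Omega\setminus W)=0$, and $\check H^D(\Omega)\to\check H^D(W)$ is injective. So $b$ vanishes on $\Omega$, and the claim follows from the exact sequence of $(Y_n,\Omega)$.
\end{proof}

\subsection{Properties of the Gromov--Witten classes}

\begin{proposition}\label{prop:GW}
The classes $\GW$ satisfy the Kontsevich--Manin axioms, the Product axiom, Enumerativity and the Ruan--Tian axiom.
\end{proposition}

\begin{proof}
The Kontsevich--Manin axioms are \cite[Theorem~1.2]{Hir}. The Product axiom is a special case of the product formula of \cite{HS}.

The virtual class of a global Kuranishi chart is defined by pulling back the Thom class along the obstruction section. At a regular stable map without automorphisms, this section is transverse and the group acts freely. The virtual class therefore restricts to the fundamental class on any open set of such maps; compare the proof of \cite[Lemma~6.11]{Hir}. This gives Enumerativity.

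For the last axiom, pull $\nu$ back to a smooth finite cover of $\Mbar_{g,n}$ that is \'etale over the smooth curves \cite[Chapter~XVI]{ACG}. Let $d_\mu$ be its degree. By \cite[Corollary~6.9]{Hir}, the $(J,t\nu)$-maps over this cover, for $t\in[0,1]$, admit an oriented global Kuranishi chart with boundary. The virtual class of the end $t=0$, and hence that of the end $t=1$, pushes forward to $d_\mu\GW_{g,n,A}$. Semipositivity is not used in this part of \cite[\S6.2]{Hir}. Over $O$, the end $t=1$ is a $d_\mu$-sheeted covering of $\Phi^{-1}(O)$ and consists of regular maps without automorphisms. We conclude as before.
\end{proof}

For $\delta\in H^2(\Mbar_{g,n+1})$, let $\deg\delta$ be its degree on the fibres of the universal curve $\Mbar_{g,n+1}\to\Mbar_{g,n}$. By the projection formula, the Fundamental class and Divisor axioms imply
\begin{equation}\label{eq:forget}
\pi_*\bigl((\ev_{n+1}^*\gamma+\delta)\cap I_{g,n+1,A}\bigr)=\bigl(\langle\gamma,A\rangle+\deg\delta\bigr)\,I_{g,n,A}
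\end{equation}
for $\gamma\in H^2(X)$, where $\pi\colon Y_{n+1}\to Y_n$.

\section{Avoiding domains with automorphisms}\label{sec:theta}

Fix a tame $J$ and $(g,A)$, and write $\fM_n=\Mbar_{g,n}^{\,J}(X,A)$. Let $B_n\subset\fM_n$ be the compact set of maps whose marked domain has a nontrivial automorphism. It contains every map with unstable domain.

\begin{proposition}\label{prop:theta}
There are integers $k\ge0$, $c>0$ and a class $\theta\in H^{2k}(Y_{n+k})$ such that
\begin{enumerate}[\normalfont(i)]
\item $\theta$ vanishes on an open neighbourhood of $\Phi(B_{n+k})$;
\item $\pi_*(\theta\cap I_{g,n+k,A})=c\,I_{g,n,A}$ for every system of classes satisfying \eqref{eq:forget}.
\end{enumerate}
\end{proposition}

If $\fM_n$ is empty, we can take $k=0$ and $\theta=c=1$. Assume from now on that it is not.

\subsection{Definition of the class}
Taming is an open condition, so $J$ is tamed by a closed form representing an integral class $L$. This class pairs to a positive integer with every nonconstant $J$-holomorphic curve. Set
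\[
d=\langle L,A\rangle+2g-2+n\ge1,\qquad k_0=(2d+1)d .
\]
Denote the first $n$ marked points by $x_1,\dots,x_n$. Add points $y_1,\dots,y_{k_0}$ and divide them into $2d+1$ consecutive \emph{rounds} of $d$ points.

Let $K\in H^2(\Mbar_{g,n+1})$ be the first Chern class of the relative dualising sheaf twisted by $x_1+\dots+x_n$. Let $K_i$ be its pullback along the map that remembers $x_1,\dots,x_n,y_i$. For $j<i$, let $D_{ij}$ be the class of the section $y_j$ of the universal curve $\Mbar_{g,n+i}\to\Mbar_{g,n+i-1}$. Define
\begin{equation}\label{eq:theta0}
\vartheta_i=\ev_{y_i}^*L+K_i-\sum_{j}D_{ij},\qquad \theta_0=\vartheta_1\cdots\vartheta_{k_0}\in H^{2k_0}(Y_{n+k_0}),
\end{equation}
where $j$ runs over the indices smaller than $i$ in the same round as $i$. The class $\vartheta_i$ is pulled back from $Y_{n+i}$. If $y_i$ is the $t^{\text{th}}$ point of its round, the factor that $\vartheta_i$ produces in \eqref{eq:forget} is $d-t+1$.

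\subsection{A single stable map}
Fix $s=(u,C,x)\in\fM_n$. Let $F^0$ be a point, carrying the marked curve $(C,x)$. Inductively, let $F^{i}$ be the total space of the family of curves over $F^{i-1}$. It carries a family with one more marked point, in which a sphere is inserted whenever the new point meets a special point. The projective variety $F^{k_0}$ maps onto the fibre of $\fM_{n+k_0}\to\fM_n$ over $s$.

Each map $F^i\to F^{i-1}$ is flat. Hence $F^{k_0}$ has pure complex dimension $k_0$, and its irreducible components correspond to sequences $(C_1,\dots,C_{k_0})$ of irreducible components of $C$. A general point of such a component is the curve $C$ with a general point $y_i\in C_i$ for each $i$.

\begin{lemma}\label{lem:component}
Let $F$ be an irreducible component of $F^{k_0}$ with $\int_F\Phi^*\theta_0\ne0$. Then the curve $(C,x,y)$ at a general point of $F$ has no nontrivial automorphism.
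\end{lemma}

\begin{proof}
Let $\kappa_i$ be the contraction of $(C,x,y_1,\dots,y_i)$ onto its stabilisation. The \emph{weight} of a component $C'\subset C$ is
\[
w(C')=\langle L,u_*[C']\rangle+\deg(\kappa_0^*K|_{C'}).
\]
The weights are nonnegative integers with sum $d$. We have $w(C')=0$ exactly if $u$ is constant on $C'$ and $\kappa_0$ contracts $C'$.

Integrating over one point at a time gives $\int_F\Phi^*\theta_0=d_1\cdots d_{k_0}$, where $d_i$ is the degree of $\vartheta_i$ on $C_i$. If $\kappa_{i-1}$ contracts $C_i$, we call the index $i$ \emph{exceptional}; in that case $d_i=w(C_i)$. Otherwise,
\begin{equation}\label{eq:di}
d_i=w(C_i)-\#\{j<i\text{ in the round of }i\mid \kappa_{i-1}(y_j)\in\kappa_{i-1}(C_i)\}.
\end{equation}
By assumption, no $d_i$ vanishes.

For exceptional $i$ we thus have $w(C_i)>0$, and there are at most $d$ components of positive weight. A component carrying two marked points is never contracted, so each component occurs for at most two exceptional indices. Hence there are at most $2d$ exceptional indices, and some round contains none. Consider this round.

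Adding a point to a component that is not contracted does not change the set of contracted components. So this set is constant during the round, and no point of the round lies on it. The number subtracted in \eqref{eq:di} is therefore the number of earlier points of the round on $C_i$. Since no $d_i$ vanishes, each component $C'$ receives at most $w(C')$ points. The round has $d=\sum w(C')$ points, so each $C'$ receives exactly $w(C')$.

In particular, no component of positive weight is contracted at the start of the round. A component of weight zero is stable because $u$ is constant on it. So the marked curve is already stable at the start of the round, and its automorphism group is finite. The round then adds a general point to every component of positive weight. Any automorphism of $(C,x,y)$ is therefore the identity on these components. The remaining components form trees of spheres. With its marked points and attaching nodes, each tree is a stable curve of genus $0$, so the automorphism is the identity there as well.
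\end{proof}

\begin{lemma}\label{lem:single}
The class $\theta_0$ vanishes on an open neighbourhood $U_s\subset Y_{n+k_0}$ of
$Z_s=\Phi\bigl(B_{n+k_0}\cap\pi^{-1}(s)\bigr)$.
\end{lemma}

\begin{proof}
Each nonconstant component of $u$ factors holomorphically through a somewhere injective curve, which is determined by its image \cite[\S2.5]{MS}. These curves have only finitely many intersections and self-intersections \cite[Appendix~E]{MS}. Identifying finitely many points of their disjoint union gives a projective curve $\Sigma$. The map $u$ is the composite of a morphism $C\to\Sigma$ and a topological embedding $\Sigma\hookrightarrow X$. If $u$ is constant, we let $\Sigma$ be a point.

Thus $\Phi$ defines a morphism $F^{k_0}\to\Sigma^{n+k_0}\times\Mbar_{g,n+k_0}$. The set $Z_s$ is the image of the Zariski closed set $F^{\mathrm{aut}}\subset F^{k_0}$ of curves with a nontrivial automorphism. So $Z_s$ is a projective variety of dimension at most $k_0$, and $H_{2k_0}(Z_s)$ is spanned by the classes of its $k_0$-dimensional components.

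Each of these is the image of a $k_0$-dimensional component $F$ of $F^{\mathrm{aut}}$. Such an $F$ is a component of $F^{k_0}$, and $\int_F\Phi^*\theta_0=0$ by Lemma~\ref{lem:component}. Hence $\theta_0$ vanishes in $H^{2k_0}(Z_s)$. As $Z_s$ is triangulable, this group is its \v Cech cohomology, which is the direct limit of the cohomology of its neighbourhoods.
\end{proof}

\subsection{Proof of Proposition \ref{prop:theta}}
For $s\in\fM_n$, let $V_s\subset\fM_n$ be the complement of the image of the compact set $B_{n+k_0}\setminus\Phi^{-1}(U_s)$. This is an open neighbourhood of $s$. Choose $s_1,\dots,s_r$ such that the sets $V_{s_\rho}$ cover $\fM_n$.

Set $k=rk_0$ and divide the $k$ added points into $r$ consecutive groups of $k_0$ points. Let $q_\rho\colon Y_{n+k}\to Y_{n+k_0}$ forget all groups except the $\rho^{\text{th}}$. Define
\[
\theta=q_1^*\theta_0\cdots q_r^*\theta_0,\qquad c=(d!)^{(2d+1)r}.
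\]

Adding a marked point to an automorphism-free curve, with a sphere inserted if necessary, gives an automorphism-free curve. Consequently, forgetting points maps $B_{n+k}$ into $B_{n+k_0}$. If an element of $B_{n+k}$ lies over $V_{s_\rho}$, its image under $q_\rho\circ\Phi$ therefore lies in $U_{s_\rho}$. This shows that
\[
\Phi(B_{n+k})\subset q_1^{-1}(U_{s_1})\cup\dots\cup q_r^{-1}(U_{s_r}).
\]
By Lemma~\ref{lem:single}, $q_\rho^*\theta_0$ lifts to cohomology relative to the $\rho^{\text{th}}$ of these open sets. The product $\theta$ lifts to cohomology relative to their union, which proves (i).

The $i^{\text{th}}$ factor of $\theta$ has the form $\ev_{n+i}^*L+\delta$ with $\delta\in H^2(\Mbar_{g,n+i})$. Pulling back along a map that forgets earlier points does not change $\deg\delta$. Apply \eqref{eq:forget} $k$ times, starting with the last point. Each round contributes $d!$, which proves (ii).\qed

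\section{Comparison with the counts of Ruan and Tian}\label{sec:RT}

\subsection{Proof of Theorem \ref{thm:RT}}\label{subsec:proofRT}
Take $k$, $c$ and $\theta$ from Proposition~\ref{prop:theta}, and let $D$ be the virtual dimension of $\fM_{n+k}$. Choose a compact neighbourhood $W$ of $\Phi(B_{n+k})$ inside the open set on which $\theta$ vanishes. Let $W'$ be the closure of $Y_{n+k}\setminus W$.

The $J$-holomorphic stable maps in $\Phi^{-1}(W')$ form a compact set, and their domains are automorphism-free. These domains lie in a relatively compact open set $V\subset\Mbar^*_{g,n+k}$. Choose a compact set $T$ whose interior meets every component of every curve in $V$. By Gromov compactness, for $\nu\in\cP(T)$ near $0$, the domain of every $(J,\nu)$-map in $\Phi^{-1}(W')$ is automorphism-free and belongs to $V$.

Let $\nu$ be such a perturbation, generic as in Lemma~\ref{lem:transversality}(i). Let $\Omega$ be the union of $W$ and the image of all $(J,\nu)$-maps with nodal domain, and set $O=Y_{n+k}\setminus\Omega$. Every $(J,\nu)$-map over $O$ is regular and has a smooth automorphism-free domain. Moreover, $\Omega$ is compact, and $\Omega\setminus W$ is covered by manifolds of dimension at most $D-2$. By Lemma~\ref{lem:lift}, $\theta\cdot\pi^*a$ lifts to a class $\tilde a\in H^D_c(O)$. For any system $I$ satisfying \eqref{eq:forget}, Proposition~\ref{prop:theta}(ii) gives
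\begin{equation}\label{eq:reduction}
c\,\langle a,I_{g,n,A}\rangle=\langle\theta\cdot\pi^*a,I_{g,n+k,A}\rangle=\langle\tilde a,I_{g,n+k,A}\rangle .
\end{equation}
If $I$ satisfies the Ruan--Tian axiom, the right-hand side is $\int_{\Phi^{-1}(O)}\Phi^*\tilde a$, which does not depend on $I$. This applies to $I=\GW$ by Proposition~\ref{prop:GW}, and both assertions follow.\qed

\subsection{A non-integral invariant}
The comparison theorem of \cite{Hir} does not hold verbatim for all targets. The invariants of the following manifold were studied by Gathmann \cite{Gat}; we include the short computation that we need.

\begin{example}\label{ex:blowup}
Let $X$ be the blow-up of $\bP^4$ at $p_1$ and $p_2$, with hyperplane class $H$ and exceptional divisors $E_1,E_2$. Let $B$ be the proper transform of the line through $p_1$ and $p_2$, and let $\epsilon$ be the class of a line in $E_1$. Set $\beta_j=\epsilon+jB$, so that
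\[
H\cdot\beta_j=E_2\cdot\beta_j=j,\qquad E_1\cdot\beta_j=j-1.
\]
Curves of class $\beta_j$ lie in fibres of the projection $X\to\bP^3$ from $p_2$. Hence only nonnegative combinations of $\epsilon$ and $B$ occur when $\beta_j$ splits. The curve $B$ is regular and is the only one in its class. The invariants of class $2B$ vanish because $c_1(B)=-1$.

The quantum product satisfies $(E_2*E_1*a,b)=(E_1*E_2*a,b)$. Take the coefficient of $\beta_2$ for $(a,b)=(H,E_1^2)$, and that of $\beta_1$ for $(a,b)=(E_1,E_1^3)$. Using $HE_i=E_1E_2=0$ and the Divisor axiom, we find
\[
\langle[B],E_1^2\rangle_{\beta_1}=4\langle E_1^3\rangle_{\beta_2},\qquad
\langle E_1^2,E_1^3\rangle_{\beta_1}=-\langle[B],E_1^3\rangle_{\epsilon}=1 .
\]
The last equality counts the line through two points of $E_1\cong\bP^3$, on which $[B]$ and $E_1^3$ restrict to $\pt$ and $-\pt$.

Now $[B]+E_1^3$ is the class of a general fibre, and no curve of class $\beta_1$ meets both a general fibre and $E_1$. Hence $\langle[B],E_1^2\rangle_{\beta_1}=-1$, and $\GW_{0,3,\beta_2}(E_1,E_1,E_1^3)=-\frac14$.
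\end{example}

\section{Embedded curves and uniqueness}\label{sec:embedded}

\subsection{Maps to projective space}
We now impose conditions on a map to $\bP^N$ that force it to be simple, however its domain degenerates. Auxiliary maps to projective space also underlie the charts of \cite{HS,AMS}. For a fixed general domain, conditions of the following kind are studied in \cite{BDW,FL}.

Call a component of a nodal curve with marked points $x_1,\dots,x_n,y_1,\dots,y_l$ \emph{essential} if it survives when we forget the $y_j$ and stabilise.

\begin{proposition}\label{prop:projective}
Given $(g,n)$, set $s=3g-3+n$. There are integers $N\ge3$, $l$ and $e$ with
\begin{equation}\label{eq:Nle}
(N+1)e=N(l+g-1),
\end{equation}
a closed subvariety $S\subset\Mbar_{g,n+l}$ of dimension $s$ that maps onto $\Mbar_{g,n}$, and points $p_1,\dots,p_l\in\bP^N$ with the following property. If $v\in\Mbar_{g,n+l}(\bP^N,e)$ satisfies $\st(v)\in S$ and $v(y_j)=p_j$ for all $j$, then $v$ is simple and is nonconstant on every essential component.
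\end{proposition}

\begin{proof}
Dimensions in this proof are complex.

\smallskip
\noindent\emph{Step 1: the variety $S$.}
Fix a very ample linear system $|H|$ on the coarse space of $\Mbar_{g,n+1}$. On each stable curve $C\in\Mbar_{g,n}$, it induces a base point free system of ample divisors, whose degree $h$ does not depend on $C$. Fix $N\ge s+3$ with $N+1$ prime to $h$. There are arbitrarily large $m$ such that $l=mh$ satisfies \eqref{eq:Nle} for an integer $e$.

Given $H_1,\dots,H_m\in|H|$, call an index $i$ \emph{good for $C$} if $H_i|_C$ is a reduced divisor that avoids the special points of $C$ and the divisors $H_j|_C$ for all good $j<i$. For given $C$ and $H_1,\dots,H_{i-1}$, this holds for general $H_i$ by Bertini's theorem. So, for fixed $C$, the tuples for which more than $s$ indices fail to be good have codimension greater than $s$ in $|H|^m$. As $C$ varies in a space of dimension $s$, a general tuple has at least $m-s$ good indices for \emph{every} $C$. All of its indices are good for general $C$. Fix such a tuple.

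Divide $y_1,\dots,y_l$ into $m$ blocks of $h$ points. Consider the smooth curves $(C,x,y)$ for which all indices are good and the $i^{\text{th}}$ block enumerates $H_i|_C$ for each $i$. Let $S$ be the closure of this set. Suppose that a point of $S$ lies over $C$ and that $i$ is good for $C$. By continuity, the image in $C$ of its $i^{\text{th}}$ block still enumerates $H_i|_C$.

\smallskip
\noindent\emph{Step 2: essential components have large degree.}
Let $p\in(\bP^N)^l$ be general and let $v\colon\tilde C\to\bP^N$ be as in the statement. Let $\kappa\colon\tilde C\to C$ be the contraction onto the $n$-pointed stabilisation. Write $C_a$ for the normalisations of the essential components, of which there are at most $2g-2+n$. Let $e_a$ be the degree of $v$ on $C_a$.

The points $y_j$ in good blocks have distinct nonspecial images in $C$. Let $l_a$ be the number of these images that lie on $C_a$. Then $l_a\ge m-s$ and $\sum l_a\ge l-sh$. Let $b_a$ be the number of them for which $v$ is nonconstant on the fibre of $\kappa$, so that $\sum(e_a+b_a)\le e$. At the other $l_a-b_a$ points, $v|_{C_a}$ takes the prescribed value $p_j$.

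A line bundle of degree $e_a$ on $C_a$ has at most $e_a+1$ independent sections. So a point of $S$ together with a map $C_a\to\bP^N$ of degree $e_a$ depends on at most $s+g+(N+1)(e_a+1)$ parameters. There are finitely many combinatorial possibilities and $p$ is general. Therefore
\begin{equation}\label{eq:ea}
N(l_a-b_a)\le s+g+(N+1)(e_a+1).
\end{equation}
Summing over $a$ gives
\[
(N+1)e\ge (N+1)\sum(e_a+b_a)\ge Nl+\sum b_a-c_0,
\]
with $c_0$ independent of $m$. By \eqref{eq:Nle}, $\sum b_a$ is bounded independently of $m$. Now \eqref{eq:ea} and $l_a\ge m-s$ show that, for $m$ sufficiently large,
\begin{equation}\label{eq:large}
e_a\ge2g+2s+1\qquad\text{for all }a.
\end{equation}
Fix such an $m$. Constant components of $v$ then lie in fibres of $\kappa$, so they form trees of spheres.

\smallskip
\noindent\emph{Step 3: injective points.}
Let $\cL$ be a line bundle on $\tilde C$ of degree at least $2g+2s$ on each essential component and of nonnegative degree on all others. We claim that $\cL$ is globally generated and that $H^1(\cL)=0$.

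Both properties hold on each tree contracted by $\kappa$. On $C_a$, they hold even after subtracting the preimages of the nodes of $C$, of which there are at most $2s$. Hence they hold on the union of the essential components and the trees over the nodes of $C$. Each remaining tree is attached at a single point, and adding it preserves both properties. This proves the claim.

Fix $\tilde C$ and a nonnegative multidegree of total degree $e$ that satisfies \eqref{eq:large}. A map $\tilde C\to\bP^N$ of this multidegree is given by a line bundle $\cL$ and $N+1$ sections, up to scale. By the claim and \eqref{eq:Nle}, these maps form a space of dimension
\[
g+(N+1)(e+1-g)-1=Nl .
\]
Let $z$ be a smooth point on a component of positive degree. The claim also applies to $\cL(-z)$. So $H^0(\cL)$ surjects onto the $1$-jets at $z$, and onto $\cL_z\oplus\cL_{z'}$ for each $z'\ne z$. Each of the conditions $dv(z)=0$ and $v(z)=v(z')$ says that a $2\times(N+1)$ matrix has rank at most $1$, and thus has codimension $N$. Letting $z'$ vary, we see that the maps with no injective point on the given component have codimension at least $N-1$.

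The stabilisation morphism from the stack of prestable curves to $\Mbar_{g,n+l}$ is flat of relative dimension $0$ \cite{Beh}. Hence the stable maps over $S$ that satisfy \eqref{eq:large} and are not simple form a locus of dimension at most $s+Nl-(N-1)<Nl$. A general $p$ is not in the image of this locus under evaluation at the $y_j$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:unique} and \ref{thm:embedded}}

\begin{lemma}\label{lem:simple}
Let $X'$ be a closed symplectic manifold of dimension at least $6$ with a tame almost complex structure $J$. Suppose that $\Theta\in H^*(X'^n\times\Mbar_{g,n})$ vanishes near the image of the $J$-holomorphic stable maps of class $A'$ that are not simple. Then, for generic $J'$ near $J$, there is an open set $O$ over which all $J'$-holomorphic stable maps are regular embeddings of smooth curves, and every multiple $b$ of $\Theta$ of degree $\vdim$ lifts to $H_c^*(O)$.

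In particular, $\langle b,I_{g,n,A'}\rangle$ is the same for all systems $I$ satisfying Enumerativity.
\end{lemma}

\begin{proof}
The image in question is compact. Let $W$ be a compact neighbourhood of it near which $\Theta$ vanishes. By Gromov compactness and the openness of simplicity, all $J'$-holomorphic stable maps with image outside $W$ are simple if $J'$ is close to $J$. Let $\Omega$ be the union of $W$ and the image of the compact set of $J'$-holomorphic stable maps that are not embeddings of smooth curves. Let $O$ be its complement and apply Lemmas~\ref{lem:transversality}(ii) and \ref{lem:lift}.
\end{proof}

Existence in Theorem~\ref{thm:unique} is Proposition~\ref{prop:GW}. Let $I$ be any assignment that satisfies the Fundamental class, Divisor and Product axioms and Enumerativity.

Fix $X$, $J$ and $(g,n,A)$. Take $k$, $c$ and $\theta$ from Proposition~\ref{prop:theta}, set $n'=n+k$, and apply Proposition~\ref{prop:projective} to $(g,n')$. Define
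\[
\eta=\PD[S]\cdot\prod_{j=1}^l\ev_{y_j}^*\pt\in H^*\bigl((\bP^N)^{n'+l}\times\Mbar_{g,n'+l}\bigr).
\]
This class vanishes on the complement of the closed set
\[
R=\{\st\in S,\ \ev_{y_j}=p_j\text{ for all }j\}.
\]
Let $\sigma>0$ be the degree of $S$ over $\Mbar_{g,n'}$. We suppress pullbacks from the notation.

By \eqref{eq:Nle}, the class $t_I=I^{\bP^N}_{g,n'+l,e}(1,\dots,1,\pt,\dots,\pt)$ lies in $H^0(\Mbar_{g,n'+l})=\bQ$. Pairing $I^{\bP^N}_{g,n'+l,e}$ with the product of $\eta$ and the point class of $\Mbar_{g,n'}$ gives $\sigma t_I$. Proposition~\ref{prop:projective} shows that Lemma~\ref{lem:simple} applies to $X'=\bP^N$ and $\Theta=\eta$. Hence $t_I=t_{\GW}$.

The number $t_{\GW}$ is computed by the Splitting and Genus reduction axioms. In the quantum cohomology ring $\bQ[H,q]/(H^{N+1}-q)$, each handle contributes a factor $(N+1)H^N$. So $t_{\GW}$ is the coefficient of $q^eH^N$ in $(N+1)^gH^{N(l+g)}$, which is $(N+1)^g$ by \eqref{eq:Nle}.

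Next, equip $X\times\bP^N$ with the product almost complex structure. Let $(u,v)$ be a stable map of class $(A,e)$ with $n'+l$ marked points. Suppose that it lies over $R$ and that its image in $Y_{n'}$ is not in $\Phi(B_{n'})$. We claim that $(u,v)$ is simple.

Forget $v$ and the $y_j$, and stabilise the map $u$. The result is not in $B_{n'}$, so its domain is stable. Thus every component on which $u$ is nonconstant is essential. On the other hand, the stabilisation of $v$ satisfies the hypotheses of Proposition~\ref{prop:projective}. So $v$ is nonconstant on every essential component, and hence on every component on which $(u,v)$ is nonconstant. On each such component, $v$ has an open set of injective points, which are injective points of $(u,v)$. The constant components are inessential, so they form trees of spheres. This proves the claim.

The image of the maps that are not simple is therefore contained in the union of two open sets, with $\theta$ vanishing on one and $\eta$ on the other. So Lemma~\ref{lem:simple} applies to $X'=X\times\bP^N$ and $\Theta=\theta\eta$. The Product and Fundamental class axioms and Proposition~\ref{prop:theta}(ii) give
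\[
\bigl\langle a\,\theta\,\eta,\ I^{X\times\bP^N}_{g,n'+l,(A,e)}\bigr\rangle
=\sigma t_I\,\langle a\,\theta,I^X_{g,n',A}\rangle
=c\,\sigma\,(N+1)^g\,\langle a,I^X_{g,n,A}\rangle
\]
for every $a\in H^{\vdim}(Y_n)$. By Lemma~\ref{lem:simple}, the left-hand side is a count of embedded curves and does not depend on $I$. This proves Theorem~\ref{thm:unique}. It also proves Theorem~\ref{thm:embedded}, with $k+l$, $\theta\eta$ and $c\sigma(N+1)^g$ in place of $k$, $\theta$ and $c$.\qed

\section{Comparison with the polyfold invariants}\label{sec:polyfold}

\subsection{Definition of the invariants via polyfolds}
Let $J$ be compatible with $\omega$. We use the following results.

\begin{enumerate}[(P1),leftmargin=30pt]
\item There is a polyfold $\cZ$, modelled on sc-Hilbert spaces, of stable maps of Sobolev class $H^3$ with exponential decay at the nodes. The map $\Phi$ is sc-smooth on it. The operator $\delbar_J$ is an oriented sc-Fredholm section, with compact zero set, of a strong bundle of $(0,1)$-forms. On level $m$, maps have class $H^{3+m}$ and forms have class $H^{2+m}$ \cite{HWZ17}.
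\item Fix an auxiliary norm and a neighbourhood of the zero set which control compactness. The class $I^{\mathrm{poly}}_{g,n,A}$ is obtained by integrating over the solution set of any transverse $\mathrm{sc}^+$-multisection controlled by them. A controlled $\mathrm{sc}^+$-section can be made transverse by adding a small multisection supported in any given neighbourhood of its non-transverse solutions \cite{HWZ17,HWZ21}.
\item The class $I^{\mathrm{poly}}_{g,n+1,A}$ can be computed from a perturbation pulled back along the forgetful map. Its solution set is the universal curve over the solution set for $n$ points. This is how the Fundamental class and Divisor axioms are obtained in \cite{Sch19}.
\end{enumerate}
Integration along the fibres in (P3) shows that $I^{\mathrm{poly}}$ satisfies \eqref{eq:forget}.

\subsection{Proof of Corollary \ref{cor:polyfold}}
Keep the notation of \S\ref{subsec:proofRT}, and let $\cZ$ be the polyfold for $n+k$ points. By \eqref{eq:main} and \eqref{eq:reduction}, it suffices to show that $I^{\mathrm{poly}}$ counts $\Phi^{-1}(O)$ when the generic perturbation $\nu\in\cP(T)$ is small enough.

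The compact set $\mathcal K=\delbar_J^{-1}(0)\cap\Phi^{-1}(W')$ consists of maps with automorphism-free domain. A chart of $\cZ$ centred at such a map needs no auxiliary marked points. Its coordinates are the gluing parameters $\mathbf a$, a deformation $\mathbf v$ of the complex structure, and a vector field $\xi$ along the map. Choose the discs around the nodes so small that they avoid $T$.

Gluing changes neither the curve nor the map outside these discs. In the chart, $\nu$ therefore defines the section
\[
(\mathbf a,\mathbf v,\xi)\longmapsto\nu(\phi_{\mathbf a,\mathbf v},\exp\xi)\circ d\phi_{\mathbf a,\mathbf v},
\]
where $\phi_{\mathbf a,\mathbf v}$ maps the complement of the discs to the universal curve and depends smoothly on $(\mathbf a,\mathbf v)$. This section is supported away from the necks, and it is smooth in the classical sense from $H^{3+m}$ to $H^{3+m}$ for every $m\ge0$. Hence it is an $\mathrm{sc}^+$-section.

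Choose an sc-smooth function $\chi\colon\cZ\to[0,1]$ that equals $1$ near $\mathcal K$. We take it to be supported in the neighbourhood from (P2) and in finitely many small bounded subsets of such charts. Then $\chi\nu$ is an $\mathrm{sc}^+$-section on $\cZ$, and its auxiliary norm tends to $0$ uniformly as $\nu\to0$.

As $\nu\to0$, the zeros of $\delbar_J-\chi\nu$ over $W'$ converge to $\mathcal K$ in $\cZ$, since the perturbation is controlled. The $(J,\nu)$-maps over $W'$ converge to $\mathcal K$ in the Gromov topology, and hence in $\cZ$. Indeed, the convergence is smooth outside the necks, and on the necks the maps are $J$-holomorphic, so the usual exponential decay estimates apply \cite[\S4.7]{MS}. For small $\nu$, both sets of solutions thus lie in the interior of $\{\chi=1\}$, and they coincide.

Represent a class in $H_c^D(O)$ by a closed form with compact support $O'\subset O$. The section $\delbar_J-\chi\nu$ is transverse over $O$. By (P2), we can make it transverse everywhere by a multisection supported outside $\Phi^{-1}(O')$. Over $O'$, the resulting solution set is the manifold of $(J,\nu)$-maps, with weight one and its standard orientation. The polyfold integral of the form is therefore its integral over $\Phi^{-1}(O)$.\qed

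\begin{thebibliography}{HWZ21}

\bibitem[ACG]{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[AMS]{AMS} M.~Abouzaid, M.~McLean and I.~Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, Geom. Funct. Anal. \textbf{34} (2024), 1647--1733.

\bibitem[BDW]{BDW} A.~Bertram, G.~Daskalopoulos and R.~Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. \textbf{9} (1996), 529--571.

\bibitem[Beh]{Beh} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. \textbf{127} (1997), 601--617.

\bibitem[CM]{CM} K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem[FL]{FL} G.~Farkas and C.~Lian, \emph{Linear series on general curves with prescribed incidence conditions}, J. Inst. Math. Jussieu \textbf{22} (2023), 2857--2877.

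\bibitem[Gat]{Gat} A.~Gathmann, \emph{Gromov--Witten invariants of blow-ups}, J. Algebraic Geom. \textbf{10} (2001), 399--432.

\bibitem[Ger]{Ger} A.~Gerstenberger, \emph{Geometric transversality in higher genus Gromov--Witten theory}, arXiv:1309.1426.

\bibitem[Hir]{Hir} A.~Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem[HS]{HS} A.~Hirschi and M.~Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. (N.S.) \textbf{30} (2024), Paper No.~87.

\bibitem[HWZ17]{HWZ17} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Applications of polyfold theory I: The polyfolds of Gromov--Witten theory}, Mem. Amer. Math. Soc. \textbf{248} (2017), no.~1179.

\bibitem[HWZ21]{HWZ21} H.~Hofer, K.~Wysocki and E.~Zehnder, \emph{Polyfold and Fredholm theory}, Springer, 2021.

\bibitem[IP13]{IP13} E.-N.~Ionel and T.~H.~Parker, \emph{A natural Gromov--Witten virtual fundamental class}, arXiv:1302.3472.

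\bibitem[IP19]{IP19} E.-N.~Ionel and T.~H.~Parker, \emph{Relating VFCs on thin compactifications}, Math. Ann. \textbf{375} (2019), 845--893.

\bibitem[KM]{KM} M.~Kontsevich and Yu.~Manin, \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. \textbf{164} (1994), 525--562.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second ed., Amer. Math. Soc., 2012.

\bibitem[OZ]{OZ} Y.-G.~Oh and K.~Zhu, \emph{Embedding property of $J$-holomorphic curves in Calabi--Yau manifolds for generic $J$}, Asian J. Math. \textbf{13} (2009), 323--340.

\bibitem[RT95]{RT95} Y.~Ruan and G.~Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. \textbf{42} (1995), 259--367.

\bibitem[RT97]{RT97} Y.~Ruan and G.~Tian, \emph{Higher genus symplectic invariants and sigma models coupled with gravity}, Invent. Math. \textbf{130} (1997), 455--516.

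\bibitem[Sch19]{Sch19} W.~Schmaltz, \emph{The Gromov--Witten axioms for symplectic manifolds via polyfold theory}, arXiv:1912.13374.

\bibitem[Sch23]{Sch23} W.~Schmaltz, \emph{Pseudocycle Gromov--Witten invariants are a strict subset of polyfold Gromov--Witten invariants}, arXiv:2308.14204.

\end{thebibliography}

\end{document}
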